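# The exact Wulff shape of self-dual FK-percolation for every q > 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manolescu and Mohanarangan proved that the correlation length of self-dual FK-percolation on $\mathbb Z^2$ becomes isotropic as $q\downarrow4$. We compute it exactly, in every direction and for every $q>4$. The Wulff shape is $\{\cosh(t_1/2)+\cosh(t_2/2)\le2\cosh(m/2)\}$ with an explicit $m=m(q)$, and the relative anisotropy is asymptotic to $\frac23e^{-2\pi^2/\sqrt{q-4}}$. More generally, we find the decay rate of the two-point function on every isoradial graph with finitely many edge directions, periodic or not.

## 1. Introduction

Fix $q>4$ and write $\sqrt q=2\cosh\lambda$ with $\lambda>0$. Let $\phi$ be the free random-cluster measure on $\mathbb Z^2$ at $p_c=\sqrt q/(1+\sqrt q)$. With $e_\theta=(\cos\theta,\sin\theta)$, define

$$\frac1{\xi(\theta)}=\lim_n-\frac1n\log\phi[0\leftrightarrow\lfloor ne_\theta\rfloor],\qquad \frac1{\zeta(\theta)}=\lim_n-\frac1n\log\phi\big[0\leftrightarrow\{x:\langle x,e_\theta\rangle\ge n\}\big].$$

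The Wulff shape is $\mathcal W_q=\{t\in\mathbb R^2:\langle t,e_\theta\rangle\le1/\xi(\theta)\text{ for all }\theta\}$. Set

$$F(\theta)=\sum_{k\ge1,\ k\text{ odd}}\frac{4\cos k\theta}{k\sinh(k\pi^2/2\lambda)},\qquad m=F(0).$$

### Previous results

- Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion [DGHMT] computed the correlation length in the diagonal direction: $1/\xi(\pi/4)=\sqrt2\,m$. They also showed that $m\sim8e^{-\pi^2/\sqrt{q-4}}$ as $q\downarrow4$.
- Duminil-Copin, Li and Manolescu [DLM] proved exponential decay on doubly periodic isoradial graphs, without identifying the rate.
- Manolescu and Mohanarangan [MM] proved that $\xi(\theta_1)/\xi(\theta_2)\to1$ and $\zeta(\theta_1)/\zeta(\theta_2)\to1$ uniformly as $q\downarrow4$. They proved a similar statement comparing rectangular isoradial lattices with angles bounded away from $0$ and $\pi$. These results come with no rate of convergence.

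Two later preprints treat analyticity of the subcritical correlation length [An] and Baxter's formulas for $q>4$ [BF]. I have seen these only in part. To my knowledge, $\xi(\theta)$ has not been rigorously computed in any non-diagonal direction for any $q>4$.

In the physics literature, the shape was predicted by Fujimoto [Fu]; see also [FO]. For the related phase boundary of the six-vertex model, see [Re].

### New results

**Theorem 1.** For every $q>4$,
$$\mathcal W_q=\Big\{t\in\mathbb R^2:\ \cosh\frac{t_1}2+\cosh\frac{t_2}2\le2\cosh\frac m2\Big\}.$$
The functions $1/\xi$ and $1/\zeta$ are respectively the support function and the radial function of this set.

This gives the sharp form of the main theorem of [MM].

**Corollary 2.** For every $q>4$,
$$\max_{\theta_1,\theta_2}\frac{\xi(\theta_1)}{\xi(\theta_2)}=\max_{\theta_1,\theta_2}\frac{\zeta(\theta_1)}{\zeta(\theta_2)}=\frac{\sqrt2\,m}{4\operatorname{arsinh}\big(\sqrt2\sinh(m/4)\big)}>1 .$$
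As $q\downarrow4$, uniformly in $\theta$, both $\xi(\theta)$ and $\zeta(\theta)$ equal
$$\frac1{\sqrt2\,m}\Big(1+\frac{m^2}{96}\cos^22\theta+O(m^4)\Big).$$
In particular, the maximal ratio is $1+(\frac23+o(1))e^{-2\pi^2/\sqrt{q-4}}$.

The proof works on general isoradial graphs. A *tiling* means an edge-to-edge tiling of the plane by unit rhombi with finitely many side directions. Its vertices are coloured alternately primal and dual. The primal diagonals of the rhombi form an isoradial graph. If $\theta_e$ is the angle at the dual corners of the rhombus containing the edge $e$, put

$$y_e=\frac{p_e}{1-p_e}=\sqrt q\,\frac{\sinh(\lambda-\lambda\theta_e/\pi)}{\sinh(\lambda\theta_e/\pi)}.$$

For a finite set $U$ of rhombi, or the corresponding graph, $\phi_U$ is the free measure. It gives $\omega$ a weight proportional to $q^{\#\text{clusters}}\prod_{e\in\omega}y_e$. For infinite $U$ we take the increasing limit. The tiling by squares gives the measure $\phi$ above.

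Given vertices $x,y$, follow any path from $x$ to $y$ along sides of rhombi. Record the directions of its steps and cancel opposite directions in pairs. The result is a counting measure $\mu_{xy}$ on $\mathbb R/2\pi\mathbb Z$. It does not depend on the path, since the steps around a rhombus cancel. For a finite measure $\mu$, write $|\mu|$ for its mass and set

$$\ell_s(\mu)=\int F(\theta-s)\,d\mu(\theta),\qquad\ell^*(\mu)=\max_s\ell_s(\mu).$$

**Theorem 3.** For every $q>4$, every tiling $\mathbb T$ and all primal vertices $x,y$, the probability $\phi_{\mathbb T}[x\leftrightarrow y]$ depends only on $q$ and $\mu_{xy}$. Moreover,
$$e^{-\ell^*(\mu_{xy})-o(|x-y|)}\le\phi_{\mathbb T}[x\leftrightarrow y]\le e^{-\ell^*(\mu_{xy})},$$
where the error term is uniform as $|x-y|\to\infty$.

This covers the anisotropic square, triangular and hexagonal lattices, as well as Penrose tilings. The rate has the same variational form as the decay rate of the massive Green function in [BdTR].

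**Corollary 4.** Let $m_1=4/\sinh(\pi^2/2\lambda)$. In every tiling and for all $x\ne y$,
$$\Big|\frac{\ell^*(\mu_{xy})}{m_1|x-y|}-1\Big|\le\frac1{e^{\pi^2/\lambda}-1}.$$

Thus the universality theorem of [MM] holds with an explicit error, on all these graphs, uniformly in their angles. The conjecture in [MM] about $p\uparrow p_c$ for $q\le4$ is not addressed here.

### Method

In §§3–4 we compute the rate of connection to a distant horizontal line in a tiling made of horizontal rows. We also show that a tilted version of this rate is additive over the rows. In §5 we prove that the two-point function depends only on $\mu_{xy}$, which is Baxter's Z-invariance [B1] for the free measure. Any direction can then play the role of the horizontal. In §6, convexity turns the resulting family of bounds into an identity.

Moving tracks by star–triangle transformations follows [GM, DLM, MM]. Comparing $r$ crossing clusters with a six-vertex sector and letting $r\to\infty$ follows [DGHMT]. We use the Bethe ansatz only for Perron eigenvalues in zero field. We do not use rotational invariance at $q=4$.

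## 2. Results used

**(T1) Basic properties** [Gr]. We use the FKG inequality, finite energy, and the fact that $\phi_U$ increases with $U$. In a finite graph, let $\mathcal D$ be the set of vertices not connected to a given set. Conditionally on $\mathcal D$, the configuration on the subgraph induced by $\mathcal D$ has law $\phi_{\mathcal D}$.

Consequently, let $U\subset U'$ with $U$ finite, and let $\partial U$ be the set of vertices of $U$ incident to an edge of $U'\setminus U$. For $x,y$ in $U$,

$$\phi_U[x\leftrightarrow y]\le\phi_{U'}[x\leftrightarrow y]\le\phi_U[x\leftrightarrow y]+\phi_{U'}[x\leftrightarrow\partial U].\tag{1}$$

**(T2) Star–triangle transformation** [DLM, §2]. Suppose three rhombi of a finite set $U$ form a hexagon. Replacing them by the other tiling of the hexagon is called a *flip*. A flip preserves the law of the connections between all primal vertices other than the inner vertex of the hexagon.

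**(T3) Exponential decay** [DLM, Theorem 1.2]. On a doubly periodic tiling, the radius of a cluster has an exponential tail under the free measure.

**(T4) Geometry of tilings.** Any two vertices are joined by a path of rhombus sides whose directions lie in an open half-circle [Ke, BMS]. Hence $\mu_{xy}$ is supported in an open half-circle. Any finite simply connected patch of a tiling can be completed, by adding finitely many rhombi, to a tiled convex polygon [dT, §4.1].

**(T5) Commuting transfer matrices** [B2, Chapter 9; Re]. Throughout, $N\in4\mathbb N$ and $r\ge2$ is even. For $\alpha\in(0,\pi)$ let $u=\lambda\alpha/\pi$. Consider the six-vertex weights

$$a=\sinh(\lambda-u),\qquad b=\sinh u,\qquad c=\sinh\lambda.$$

The weight $a$ is for arrows pointing up and left, or down and right. The weight $b$ is for up and right, or down and left. Give each horizontal arrow an extra factor $e^{H/2}$ if it points right and $e^{-H/2}$ if it points left.

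Let $T_{N,r}(\alpha,H)$ be the row transfer matrix on a ring of $N$ sites, restricted to states with $N/2+r$ up arrows. It is nonnegative and irreducible. Call its Perron eigenvalue $\Lambda_{N,r}(\alpha,H)$. For fixed $N,r,H$, these matrices commute for different $\alpha$, so they share a positive eigenvector. When $H=0$, the Perron eigenvalue is unchanged by reversing all arrows or exchanging $a$ and $b$.

**(T6) Bethe ansatz** [DKKMT, §1.3 and Theorems 3–5]. For $\eta>0$, let $\psi_\eta$ be the odd analytic function on $|\operatorname{Im}z|<\eta$ with
$$e^{i\psi_\eta(z)}=\frac{\sinh(\eta+iz)}{\sinh(\eta-iz)}.$$
It satisfies $\psi_\eta(z+\pi)=\psi_\eta(z)+2\pi$.

Fix $r$ and put $n=N/2-r$, which is even. For large $N$ there are real numbers $x_1<\dots<x_n$, symmetric about $0$, with the following three properties.

(i) The function $\chi_N(z)=\psi_{\lambda/2}(z)-\frac1N\sum_j\psi_\lambda(z-x_j)$ satisfies $N\chi_N(x_j)=\pi(2j-n-1)$.

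(ii) The measures $\frac1N\sum_j\delta_{x_j}$ converge weakly to $\rho(x)\,dx$ on $[-\pi/2,\pi/2]$, where
$$\rho(z)=\frac1{2\lambda}\sum_{l\in\mathbb Z}\frac1{\cosh(\pi(z+l\pi)/\lambda)}$$
solves $2\pi\rho(z)=\psi_{\lambda/2}'(z)-\int_{-\pi/2}^{\pi/2}\psi_\lambda'(z-x)\rho(x)\,dx$.

(iii) We have $\Lambda_{N,r}(\alpha,0)=E_{N,r}(z_\alpha)$, where $z_\alpha=i\lambda(\frac12-\frac\alpha\pi)$ and
$$E_{N,r}(z)=A(z)+\overline{A(\bar z)},\qquad A(z)=\sinh^N\!\big(\tfrac\lambda2-iz\big)\prod_{j=1}^n\frac{\sin(z-x_j-i\lambda)}{\sin(z-x_j)}.$$

We also record some properties of $F$. Put $\sigma=e^{-\pi^2/2\lambda}$. Expanding $1/\sinh$ as a geometric series gives

$$F(\theta)=2\sum_{l\ge1,\ l\text{ odd}}\log\frac{1+2\sigma^l\cos\theta+\sigma^{2l}}{1-2\sigma^l\cos\theta+\sigma^{2l}}.\tag{2}$$

So $F$ is an odd, strictly increasing function of $\cos\theta$, and $F'<0$ on $(0,\pi)$. In particular,

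$$F(\alpha-s)>F(\alpha+s)\qquad\text{for }\alpha,s\in(0,\pi).\tag{3}$$

## 3. Ratios of Perron eigenvalues

**Lemma 5.** For fixed $r$ and $\alpha$,
$$\lim_{N\to\infty}\log\frac{\Lambda_{N,r}(\alpha,0)}{\Lambda_{N,2}(\alpha,0)}=-(r-2)F(\alpha-\tfrac\pi2).$$

*Proof.* We locate the zeros of $E_{N,r}$ in the annulus $\mathcal A=\{|\operatorname{Im}z|<\lambda/2\}/\pi\mathbb Z$. Since $n$ is even,
$$E_{N,r}=A\cdot(1+e^{iN\chi_N}).$$

By (ii), $\chi_N'-2\pi\rho\to0$ uniformly on $\mathcal A$, because $\psi_\lambda'$ is periodic and analytic on a wider strip. Also $\operatorname{Re}\rho>0$ on $\mathcal A$, because $\operatorname{Re}(1/\cosh w)>0$ for $|\operatorname{Im}w|<\pi/2$. Integrating along vertical segments, we find $\delta>0$ such that, for large $N$,

$$\chi_N'(x)\ge\delta,\qquad\operatorname{Im}\chi_N(x+iy)\ge\delta y\qquad(x\in\mathbb R,\ 0\le y<\lambda/2).\tag{4}$$

The function $A$ has no zeros in $0\le\operatorname{Im}z\le\lambda/2$. By (4) and conjugation symmetry, all zeros of $E_{N,r}$ in $\overline{\mathcal A}$ are therefore real.

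On $[x_1,x_1+\pi)$, the function $N\chi_N$ increases by $2\pi(N-n)$. So $1+e^{iN\chi_N}$ has exactly $N-n$ zeros there, all simple. By (i), the first $n$ are the $x_j$, and these cancel the simple poles of $A$. The other $2r$ lie in $(x_n,x_1+\pi)$. This interval is centred at $\pi/2$ and has length at most $2\pi(2r+1)/(\delta N)$. Hence $E_{N,r}$ is holomorphic on $\overline{\mathcal A}$ and has exactly $2r$ zeros there, all tending to $\pi/2$.

On $\operatorname{Im}z=\lambda/2$, each quotient in the product defining $A$ has modulus $1$. By (4), on this line,
$$|E_{N,r}(z)|=|\sinh(\tfrac\lambda2-iz)|^N\big(1+O(e^{-\delta\lambda N/2})\big).$$
Thus $\log|E_{N,r}/E_{N,2}|\to0$ uniformly on $\partial\mathcal A$.

Let $\mathcal G$ be the Dirichlet Green function of $\mathcal A$, with singularity $-\log|z-w|$. Remove the logarithmic singularities at the zeros using $\mathcal G$ and apply the maximum principle. This gives
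$$\log|E_{N,r}(z_\alpha)/E_{N,2}(z_\alpha)|\to-2(r-2)\,\mathcal G(z_\alpha,\pi/2).$$
Finally, periodising the Green function of a strip gives
$$\mathcal G(z_\alpha,\tfrac\pi2)=\sum_{l\in\mathbb Z}\sum_{k\ge1}\frac2k\sin(k\alpha)\sin\frac{k\pi}2\,e^{-k\pi^2|l+1/2|/\lambda}=\tfrac12F(\alpha-\tfrac\pi2).\qquad\square$$

## 4. Row tilings

Let $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_P)\in(0,\pi)^P$ with $P$ even, extended periodically. The *row tiling* $\mathbb L=\mathbb L(\boldsymbol\alpha)$ has as its $h$-th row the rhombi with sides $1$ and $e^{i\alpha_h}$.

Label its vertices $(j,h)\in\mathbb Z^2$ by column and height, with $(j,h)$ primal when $j+h$ is even. For $z\in2\mathbb Z\times P\mathbb Z$ put $g(z)=-\log\phi_{\mathbb L}[0\leftrightarrow z]$. By FKG and (T3), $\lim_kg(kz)/k$ extends to a norm $\|\cdot\|$ on $\mathbb R^2$, and $g\ge\|\cdot\|$. Define

$$V_{\boldsymbol\alpha}(H)=\inf_{v\in\mathbb R}\big(\|(v,P)\|-Hv\big)=\inf_{j\in2\mathbb Z,\ n\ge1}\frac{g(j,nP)-Hj}n.\tag{5}$$

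For $|H|<\|(1,0)\|$ this function is finite and concave, hence continuous. Put
$$w_{N,r}(\alpha,H)=-\frac1r\log\frac{\Lambda_{N,r}(\alpha,H)}{\Lambda_{N,2}(\alpha,0)}.$$

**Proposition 6.** If $|H|<\|(1,0)\|$, then
$$\lim_{r\to\infty}\limsup_{N\to\infty}\Big|V_{\boldsymbol\alpha}(H)-\sum_{h=1}^Pw_{N,r}(\alpha_h,H)\Big|=0.$$
In particular, by Lemma 5,
$$V_{\boldsymbol\alpha}(0)=\sum_{h=1}^PF(\alpha_h-\tfrac\pi2).\tag{6}$$

*Proof.* Write $w=\sum_{h=1}^Pw_{N,r}(\alpha_h,H)$. Let $\mathcal C$ be the cylinder formed by rows $1,\dots,M$, with columns taken modulo $N$ and $M\in P\mathbb N$. Let $\mathcal N$ be the number of clusters joining its bottom to its top.

**Step 1: the Baxter–Kelland–Wu correspondence** [BKW].

In each rhombus draw two circular arcs joining midpoints of sides. Centre them at the dual corners if the primal edge is open, and at the primal corners otherwise. The arcs form closed loops and $N$ curves with endpoints on the boundary. Call a curve from bottom to top a *through-line*.

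The curves and loops cut $\mathcal C$ into regions, one for each primal or dual cluster. If there are $2l>0$ through-lines, exactly $2l$ regions join bottom to top, and they are alternately primal and dual. If there are none, at most one region does. So, for $r\ge2$, we have $\mathcal N\ge r$ if and only if there are at least $2r$ through-lines.

On this event, choose a through-line by a fixed rule. Let $X$ be its displacement in the coordinate $j$, measured in the universal cover. Then $|X|\le NM$. By planarity, every other through-line and every open bottom-to-top path has displacement within $N$ of $X$. Define
$$W_r(H)=\phi_{\mathcal C}\big[\mathbf 1_{\mathcal N\ge r}\,e^{rHX}\big].$$

Give a rhombus of angle $\alpha$ weight $a$ if its arcs surround the corners of angle $\alpha$, and weight $b$ otherwise. By Euler's formula, the FK weight of a configuration is proportional to the product of these weights times $\sqrt q^{\,\#\text{closed loops}}$, up to a factor between $1$ and $q^{N/2}$.

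Now orient all curves and loops. Give an arc that turns by the signed angle $\beta$ the factor $e^{\lambda\beta/2\pi}$. Give each rightward or leftward crossing of a non-horizontal side the factor $e^{\pm H/2}$. Summing over the arcs compatible with given arrows yields the weights of (T5). Indeed, the two turns cancel at vertices of types $a$ and $b$, and
$$a\,e^{\pm u}+b\,e^{\mp(\lambda-u)}=c.$$

In the sector with $N/2+r$ up arrows, upward through-lines outnumber downward ones by $2r$. All closed loops are then contractible, and each contributes $2\cosh\lambda=\sqrt q$. Each of the other $N$ curves turns by $0$ or $\pm\pi$ in total. Those that are not through-lines have displacement at most $N$. The through-lines together contribute $e^{rHX}$, up to a factor bounded independently of $M$.

Write $\asymp$ for equality up to factors bounded above and below independently of $M$. We have shown that
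$$Z_M\,W_r(H)\asymp\Big\langle\mathbf 1,\prod_{h=1}^MT_{N,r}(\alpha_h,H)\,\mathbf 1\Big\rangle\asymp\prod_{h=1}^M\Lambda_{N,r}(\alpha_h,H),$$
where $Z_M$ does not depend on $r$ or $H$. The second comparison uses the common positive eigenvector. Therefore
$$W_r(H)/W_2(0)\asymp e^{-rwM/P}.\tag{7}$$
Moreover,
$$e^{-C_0M/P}\le W_2(0)\le1,\tag{8}$$
with $C_0$ independent of $N\ge8$. For the lower bound, use finite energy to force two fixed disjoint zigzag paths to be clusters.

**Step 2: lower bound on $w$.**

Let $M=kP$ and $H'=rH/(r-1)$, with $r$ so large that $|H'|<\|(1,0)\|$. If $\mathcal N\ge r$ and $X=x$, then some $r$ bottom vertices lie in distinct clusters, each containing a crossing with displacement within $N$ of $x$.

Fix these vertices and reveal their clusters in turn. Once the first crossing cluster is removed, the remaining graph has no non-contractible cycle. Its components therefore lift to subgraphs of $\mathbb L$, and they carry free measures. By (T1) and (5), each later cluster contains the required crossing with conditional probability at most
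$$\sum_{j\text{ even},\ |j-x|\le N}e^{-g(j,M)}\le C\,e^{-kV_{\boldsymbol\alpha}(H')-H'x}.$$
Here $C$, and $C'$ below, are independent of $k$ and $x$. Since $(r-1)H'=rH$, summing over $x$ and the starting vertices gives
$$W_r(H)\le C'M\,e^{-(r-1)kV_{\boldsymbol\alpha}(H')}.$$
Let $k\to\infty$ and use (7) and (8):
$$rw\ge(r-1)V_{\boldsymbol\alpha}(H')-C_0.$$
By continuity of $V_{\boldsymbol\alpha}$, we get $\liminf_r\liminf_Nw\ge V_{\boldsymbol\alpha}(H)$.

**Step 3: upper bound on $w$.**

Fix $z=(j_0,nP)$ with $j_0$ even and $n\ge1$. Put $d(j,h)=j-j_0h/(nP)$. Let $Q$ be the subgraph of $\mathbb L$ induced by $\{|d|\le R,\ |h|\le R\}$. Choose the integer $R$ so large that:

- $d$ changes by less than $R$ along any edge;
- $Q$ contains a path from $0$ to $z$ within $0\le h\le nP$;
- $\phi_Q[0\leftrightarrow z]-\phi_{\mathbb L}[0\leftrightarrow Q^c]\ge\frac12e^{-g(z)}$.

The last condition can be met by (T3).

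Take $M=knP$ and $N>4R(r+1)$. Let $\mathcal C'$ be the subgraph of $\mathbb L$ induced by $\{0\le d<N,\ 0\le h\le M\}$. It is obtained from $\mathcal C$ by deleting the edges that cross the line $d=0$. These edges are all closed with probability at least $e^{-C_zk}$, where $C_z$ is independent of $N,r,k$. Conditionally on that event, the measure is $\phi_{\mathcal C'}$.

For $1\le l\le r$ and $0\le i\le k$, put $x_{l,i}=(4lR,0)+iz$. Let $B$ be the set of vertices of $\mathcal C'$ outside the $r$ tubes $\{|d-4lR|\le R\}$. For $i<k$ define
$$E_{l,i}=\{x_{l,i}\leftrightarrow x_{l,i+1}\}\cap\{x_{l,i}\not\leftrightarrow B\}.$$

These events are not monotone, but they are positively correlated. The argument is in the spirit of [BHK]. Let $\mathcal D$ be the set of vertices not connected to $B$. Put $f_{l,i}=\phi_{\mathcal D}[x_{l,i}\leftrightarrow x_{l,i+1}]$, read as $0$ unless both points lie in $\mathcal D$. This is increasing in $\mathcal D$, hence decreasing in $\omega$. Applying FKG first to $\phi_{\mathcal D}$ and then to $\phi_{\mathcal C'}$,
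$$\phi_{\mathcal C'}\Big[\bigcap E_{l,i}\Big]\ge\phi_{\mathcal C'}\Big[\prod f_{l,i}\Big]\ge\prod\phi_{\mathcal C'}[f_{l,i}]=\prod\phi_{\mathcal C'}[E_{l,i}].$$

If $x_{l,i}+Q\subset\mathcal C'$, the choice of $R$ gives $\phi_{\mathcal C'}[E_{l,i}]\ge\frac12e^{-g(z)}$. The number of remaining factors is bounded independently of $k$. Each of them is bounded below independently of $k$, by finite energy.

On $\bigcap E_{l,i}$ there are $r$ distinct crossing clusters, and $|X-kj_0|\le N$. Hence, with $c'>0$ independent of $k$,
$$W_r(H)\ge c'e^{-C_zk}\big(\tfrac12e^{-g(z)+Hj_0}\big)^{rk}.$$
By (7) and (8),
$$w\le\frac{C_z}{nr}+\frac{\log2+g(z)-Hj_0}n.$$
Let $N\to\infty$, then $r\to\infty$, and take the infimum over $z$. The term $\log2$ disappears on replacing $z$ by its multiples. So (5) gives $\limsup_r\limsup_Nw\le V_{\boldsymbol\alpha}(H)$. $\square$

## 5. Z-invariance of the free two-point function

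For $q>4$, boundary conditions can be felt at any distance. Thus (T2) does not immediately give an identity in infinite volume. We first prove an exponential bound that holds uniformly over tilings, and then use it to remove the boundary.

An *upward path* is a finite path of unit steps with directions in $(0,\pi)$. A *lens* $L$ is a sequence of upward paths $\gamma_0,\dots,\gamma_k$ with common endpoints, each obtained from the previous one by moving it to the right across one rhombus. These $k$ rhombi belong to the lens, and the $\gamma_i$ are its *sections*.

The *column* along an upward path $\gamma$ is the set of rhombi between $\gamma$ and its horizontal translate by one unit. Let $S(L)$ be the tiled horizontal strip obtained by attaching infinitely many columns to the left of $\gamma_0$ and to the right of $\gamma_k$. A single path $\gamma$ is a lens, and $S(\gamma)$ consists of rows.

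**Lemma 7.**

(a) Let a convex polygon be tiled by rhombi with no horizontal side. Every upward path along rhombus sides in it is part of a section of a lens whose rhombi are those of the polygon.

(b) If $x,y$ are primal vertices on a section $\gamma$ of a lens $L$, then $\phi_{S(L)}[x\leftrightarrow y]=\phi_{S(\gamma)}[x\leftrightarrow y]$.

(c) Cut $\gamma$ at $x$ and $y$ into three parts $\gamma^-,\gamma^0,\gamma^+$. Permuting the steps within each part does not change $\phi_{S(\gamma)}[x\leftrightarrow y]$.

*Proof.* (a) Extend the path to the lowest and highest vertices of the polygon. If it is not the right boundary, take a maximal run of steps that have a rhombus on their right. The first step of the run is the lower-left side of its rhombus, and the last is an upper-left side. So at some vertex $v$, a lower-left side is followed by an upper-left side. Both rhombi contain the points just to the right of $v$, so they coincide. Move the path across this rhombus and repeat. Do the same on the left.

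(b) Keep only $J$ columns on each side of $L$. If $\gamma\ne\gamma_k$, the rhombus between $\gamma_{k-1}$ and $\gamma_k$ forms a hexagon with two rhombi of the adjacent column. A flip moves it through that column, and $J$ flips move it through all of them. The columns then run along $\gamma_{k-1}$.

Repeat this on both sides until the $2J$ columns run along $\gamma$, with the rhombi of $L$ outside them. No flip has its inner vertex on $\gamma$, so by (T2) the probability of $x\leftrightarrow y$ is unchanged.

Apply (1) with $U$ the union of these $2J$ columns. The event $x\leftrightarrow\partial U$ requires an open edge in each of the $J$ columns on one side. The height is fixed, so by finite energy this probability tends to $0$. Let $J\to\infty$.

(c) Two paths that differ by exchanging consecutive distinct steps are the two sections of a lens. Apply (b) to each. $\square$

Call $s$ *admissible* for $\mu$ if $\mu$ is supported in $(s-\frac\pi2,s+\frac\pi2)$.

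**Lemma 8.** In every tiling, $\phi_{\mathbb T}[x\leftrightarrow y]\le e^{-\ell_s(\mu_{xy})}$ whenever $s$ is admissible for $\mu_{xy}$.

*Proof.* First consider a strip $S(\gamma)$, where $\gamma=\gamma^-\gamma^0\gamma^+$ and $\gamma^0$ runs from $x$ to $y$. We claim that
$$p:=\phi_{S(\gamma)}[x\leftrightarrow y]\le e^{-\ell_{\pi/2}(\mu_{xy})}.\tag{9}$$
By adding rows, we may assume that $\gamma^\pm$ have even length.

Let $\gamma^{(k)}=\gamma^-(\gamma^0)^k\gamma^+$. By Lemma 7(c) and monotonicity, the endpoints of each copy of $\gamma^0$ are connected in $S(\gamma^{(k)})$ with probability at least $p$. By FKG and finite energy, the endpoints of $\gamma^{(k)}$ are connected with probability at least $c'p^k$.

On the other hand, $S(\gamma^{(k)})$ is one period of a row tiling. By (5) and (6), the same probability is at most $Ce^{-k\ell_{\pi/2}(\mu_{xy})}$. The constants $c',C$ do not depend on $k$, so (9) follows.

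Now take a simply connected finite patch $U$ of $\mathbb T$ containing a path from $x$ to $y$ as in (T4). Complete $U$ to a tiled convex polygon, and rotate the direction $s$ to the vertical. For all but finitely many admissible $s$, no rhombus of the polygon has a horizontal side. Lemma 7(a,b) and (9) then give $\phi_U[x\leftrightarrow y]\le e^{-\ell_s(\mu_{xy})}$. Continuity extends this to all admissible $s$. Let $U$ increase to $\mathbb T$. $\square$

Recall that $F>0$ on $(-\frac\pi2,\frac\pi2)$. For a finite set $\Theta$ of directions, fix an admissible $s$ for each subset of $\Theta$ lying in an open half-circle. Lemma 8 then gives $c_\Theta>0$ such that, in every tiling,
$$\operatorname{supp}\mu_{xz}\subset\Theta\quad\Longrightarrow\quad\phi_{\mathbb T}[x\leftrightarrow z]\le e^{-c_\Theta|x-z|}.\tag{10}$$

**Proposition 9.** The probability $\phi_{\mathbb T}[x\leftrightarrow y]$ depends only on $\mu_{xy}$.

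*Proof.* Suppose $(\mathbb T,x,y)$ and $(\mathbb T',x',y')$ give the same measure $\mu$. Take large simply connected finite patches $U\subset\mathbb T$ and $U'\subset\mathbb T'$, each containing a path as in (T4). Assume that $U$ covers the ball of radius $R$ about $x$. Complete the patches to tiled convex polygons $L,L'$.

Rotate both so that $\mu$ is supported in $(0,\pi)$ and no rhombus side is horizontal. By Lemma 7(a), $L$ and $L'$ are lenses with sections $\gamma\ni x,y$ and $\gamma'\ni x',y'$.

Let $\hat L$ be the lens obtained by attaching $\gamma'^-$ below $L$ and $\gamma'^+$ above it. It has the section $\hat\gamma=\gamma'^-\gamma\gamma'^+$. By Lemma 7(b,c) and monotonicity,
$$\phi_{U'}[x'\leftrightarrow y']\le\phi_{S(\gamma')}[x'\leftrightarrow y']\le\phi_{S(\hat\gamma)}[x\leftrightarrow y]=\phi_{S(\hat L)}[x\leftrightarrow y].$$

The strip $S(\hat L)$ extends to a tiling of the plane by adding rows. For $z\in U$, the measure $\mu_{xz}$ is the same there as in $\mathbb T$, since it can be computed along a path in $U$. Let $\Theta$ be the set of directions of $\mathbb T$. By (1) and (10),
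$$\phi_{S(\hat L)}[x\leftrightarrow y]\le\phi_{\mathbb T}[x\leftrightarrow y]+\sum_{z\in\mathbb T,\ |z-x|\ge R}e^{-c_\Theta|z-x|}.$$
Let $R\to\infty$, and then let $U'$ increase to $\mathbb T'$. This gives $\phi_{\mathbb T'}[x'\leftrightarrow y']\le\phi_{\mathbb T}[x\leftrightarrow y]$. The reverse inequality follows by symmetry. $\square$

## 6. Proof of Theorem 3

By Proposition 9 we may write $g(\mu)=-\log\phi_{\mathbb T}[x\leftrightarrow y]$ when $\mu_{xy}=\mu$. Every counting measure of even mass supported in an open half-circle occurs in a rotated row tiling. The function $g$ is invariant under rotations and reflections.

Fix a finite set $I\subset(0,\pi)$. Identify $(\mu,j)\in\mathbb R_+^I\times\mathbb R$ with the measure $\mu+j_+\delta_0+j_-\delta_\pi$. Let $\nu,\nu'$ be integer points of this cone with even mass. Some row tiling contains primal vertices $x,y,z$ with $\mu_{xy}=\nu$, $\mu_{yz}=\nu'$ and $\mu_{xz}=\nu+\nu'$, where the sum is taken in the cone. FKG and finite energy give
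$$|g(\nu+\nu')-g(\nu)|\le g(\nu')\le C_I|\nu'|.$$

So $g$ is subadditive and Lipschitz. Therefore $\tau(\nu)=\lim_kg(k\nu)/k$ extends to a convex, positively homogeneous, Lipschitz function on the cone, and
$$\tau(\nu)\le g(\nu)\le\tau(\nu)+o(|\nu|).\tag{11}$$
The error is uniform, by the Lipschitz bound and compactness of the set of directions in the cone.

By rotation, $\tau$ is defined on all finitely supported positive measures carried by an open half-circle. It is invariant under rotations and reflections. In a given tiling, only finitely many supports occur and $|\mu_{xy}|\le C|x-y|$. By (11), it remains to prove that $\tau=\ell^*$.

The norm of §4 satisfies $\|(v,P)\|=\tau(\sum_h\delta_{\alpha_h},v)$ and $\|(1,0)\|=\tau(\delta_0)>0$. Put
$$V(\alpha,H)=\min_j\big(\tau(\delta_\alpha,j)-Hj\big).$$
Apply Proposition 6 to $\boldsymbol\alpha$ and to each pair $(\alpha_h,\alpha_h)$. For $\mu$ supported in $(0,\pi)$ and $|H|<\tau(\delta_0)$, we obtain

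$$\min_j\big(\tau(\mu,j)-Hj\big)=\int V(\alpha,H)\,d\mu(\alpha),\tag{12}$$

$$\min_j\tau(\mu,j)=\ell_{\pi/2}(\mu).\tag{13}$$

These identities hold first for integer $\mu$ of even mass, and then for all $\mu$ by homogeneity and the Lipschitz bound. The minima are attained because $\tau(\mu,j)=\tau(\delta_0)|j|+O(1)$.

Write $\dot\ell_s=\partial_s\ell_s$.

**Step 1. If $s$ is admissible for $\mu$, then $\tau(\mu)\ge\ell_s(\mu)$, with equality when $\dot\ell_s(\mu)=0$.**

Rotate so that $s=\pi/2$. The inequality follows from (13).

Suppose $\dot\ell_{\pi/2}(\mu)=0$, and let $j$ attain the minimum in (13). If $j>0$, then $\pi/2-\varepsilon$ is admissible for $\mu+j\delta_0$ when $\varepsilon>0$ is small. The inequality just proved gives
$$\ell_{\pi/2}(\mu)=\tau(\mu,j)\ge\ell_{\pi/2-\varepsilon}(\mu)+jF(\tfrac\pi2-\varepsilon)=\ell_{\pi/2}(\mu)+j\,|F'(\tfrac\pi2)|\,\varepsilon+O(\varepsilon^2).$$
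This is impossible. The case $j<0$ is symmetric. So $j=0$, and equality holds.

In particular, $\tau(\delta_0)=F(0)=m$.

The maximiser of $\ell_s(\mu)$ need not be admissible. The remaining steps deal with this.

**Step 2. If $\alpha,s\in(0,\pi)$ and $|\alpha-s|<\pi/2$, then**
$$V(\alpha,F(s))=F(\alpha-s).\tag{14}$$

For $s=\pi/2$ this is (13). By reflection, we may assume $s<\pi/2$.

Let $\mu$ be supported in $(0,s+\pi/2)$ with $\dot\ell_s(\mu)>0$. Since $\dot\ell_s(\delta_0)=F'(s)<0$, there is $j_0>0$ with $\dot\ell_s(\mu+j_0\delta_0)=0$. By Step 1, the convex function $j\mapsto\tau(\mu,j)-jF(s)$ is at least $\ell_s(\mu)$ for $j\ge0$, with equality at $j_0$. A local minimum of a convex function is global, so (12) gives
$$\int V(\cdot,F(s))\,d\mu=\ell_s(\mu).$$

Choose $\beta\in(s,s+\pi/2)$, so that $\dot\ell_s(\delta_\beta)>0$. Apply the last identity to $\delta_\beta$ and to $\delta_\beta+\varepsilon\delta_\alpha$ with $\varepsilon$ small. Subtracting gives (14).

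**Step 3. Identity (14) holds for all $\alpha,s\in(0,\pi)$.**

Consider the row tiling with constant angle $\alpha$, and the dual unit ball of its norm:
$$K_\alpha=\{(H,Y):Hj+Yh\le\|(j,h)\|\text{ for all }j,h\}.$$
This set is invariant under negation. It is also invariant under exchanging the coordinates, since the tiling is symmetric about a diagonal of a rhombus. For $|H|<m$, its vertical section at $H$ is $[-V(\alpha,-H),V(\alpha,H)]$. The endpoints of this section are the only points of $\partial K_\alpha$ with first coordinate $H$.

Let
$$\Gamma(s)=\big(F(s),F(\alpha-s)\big).$$
By Step 2, $\Gamma(s)\in\partial K_\alpha$ for $s\in[\frac\alpha2,\frac\alpha2+\frac\pi2]$. The two symmetries of $K_\alpha$ act on $\Gamma$ as $s\mapsto s+\pi$ and $s\mapsto\alpha-s$. The images of that interval under the group they generate cover $\mathbb R$. Hence
$$\Gamma(s)\in\partial K_\alpha\quad\text{for all }s\in\mathbb R.\tag{15}$$

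For $s\in(0,\pi)$, the points $\Gamma(s)$ and $\Gamma(-s)$ have the same first coordinate $F(s)\in(-m,m)$. By (3), $\Gamma(s)$ is the upper one. This proves (14).

**Step 4. Conclusion.**

Let $\mu$ be supported in $(0,\pi)$. The convex function $j\mapsto\tau(\mu,j)$ has asymptotic slopes $\pm m$. Legendre duality, (12) and (14) give
$$\tau(\mu)=\sup_{|H|<m}\min_j\big(\tau(\mu,j)-Hj\big)=\sup_{s\in(0,\pi)}\ell_s(\mu)=\ell^*(\mu).$$
The last equality uses (3). Rotation gives the general case. $\square$

## 7. Proofs of the remaining statements

**Proof of Theorem 1.** Let $\vartheta_\sigma(s)=\sum_{n\in\mathbb Z}\sigma^{n^2}e^{ins}$. By (2) and Jacobi's triple product,
$$e^{F(s)/2}=\vartheta_\sigma(s)/\vartheta_\sigma(s+\pi).$$
We use the classical identities
$$\vartheta_\sigma(s)^2+\vartheta_\sigma(s+\pi)^2=2\vartheta_{\sigma^2}(0)\,\vartheta_{\sigma^2}(2s),\qquad\vartheta_\sigma(s)\,\vartheta_\sigma(s+\pi)=\vartheta_{\sigma^2}(\pi)\,\vartheta_{\sigma^2}(2s+\pi).$$
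To check them, expand the left sides as sums over $(n_1,n_2)$. The terms with $n_1+n_2$ odd cancel. In the others, substitute $(n_1,n_2)=(n+l,n-l)$.

Dividing the two identities shows that $\cosh(F(s)/2)$ is a constant multiple of $\vartheta_{\sigma^2}(2s)/\vartheta_{\sigma^2}(2s+\pi)$. Replacing $s$ by $\pi/2-s$ inverts this ratio. The product below is therefore constant, and evaluating it at $s=0$ gives
$$\cosh\frac{F(s)}2\,\cosh\frac{F(\pi/2-s)}2=\cosh\frac m2.\tag{16}$$

The vertex $(x_1,x_2)$ of $\mathbb Z^2$ has coordinates $(j,h)=(x_1+x_2,x_1-x_2)$ in the tiling by squares. So $\mathcal W_q$ is the image of $K_{\pi/2}$ under $(H,Y)\mapsto t=(H+Y,H-Y)$. Also
$$\cosh\frac{t_1}2+\cosh\frac{t_2}2=2\cosh\frac H2\cosh\frac Y2.$$

By (15) and (16), the image of $\Gamma$ lies both on $\partial\mathcal W_q$ and on the boundary of the convex set in the theorem. This image is connected and invariant under $t\mapsto-t$, so it is the whole of each boundary. The two convex sets therefore coincide.

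The norm $\|\cdot\|_q$ with $\|e_\theta\|_q=1/\xi(\theta)$ is the support function of its dual ball $\mathcal W_q$. By Theorem 3 and a union bound,
$$1/\zeta(\theta)=\min\{\|x\|_q:\langle x,e_\theta\rangle\ge1\}=\max\{R:Re_\theta\in\mathcal W_q\}.\qquad\square$$

**Proof of Corollary 2.** The radial function $R(\theta)=1/\zeta(\theta)$ solves
$$\cosh\frac{R\cos\theta}2+\cosh\frac{R\sin\theta}2=2\cosh\frac m2.$$
Since $v\mapsto\cosh\sqrt v$ is strictly convex, $R$ is strictly increasing on $[0,\pi/4]$. Its extreme values are
$$R(0)=4\operatorname{arsinh}\big(\sqrt2\sinh(m/4)\big),\qquad R(\pi/4)=\sqrt2\,m.$$
The support function lies between these values, and it equals $R$ on the axes of symmetry. This proves the first formula.

Taylor expansion gives
$$\frac{R^2}8+\frac{R^4(1+\cos^22\theta)}{768}=\frac{m^2}4+\frac{m^4}{192}+O(m^6).$$
Hence
$$R(\theta)=\sqrt2\,m\Big(1-\frac{m^2}{96}\cos^22\theta+O(m^4)\Big).$$
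In $1/\xi(\theta)=\max_{\theta'}R(\theta')\cos(\theta'-\theta)$, this expansion forces a maximiser to satisfy $\theta'-\theta=O(m^2)$. So $1/\xi$ has the same expansion. Finally, $m^2/96\sim\frac23e^{-2\pi^2/\sqrt{q-4}}$. $\square$

**Proof of Corollary 4.** Rotate so that $\mu=\mu_{xy}$ is supported in $(0,\pi)$. Put $\hat\mu_k=\int e^{ik\theta}d\mu$, so that $\hat\mu_1=y-x$. For odd $k$ and $\theta\in(0,\pi)$,
$$|e^{ik\theta}-e^{i\theta}|=2\big|\sin\tfrac{k-1}2\theta\big|\le(k-1)\sin\theta.$$
Hence $|\hat\mu_k|\le k|y-x|$.

The term $k=1$ of $\ell_s(\mu)$ has maximum $m_1|y-x|$ over $s$. The sum of the other terms is bounded in absolute value by
$$|y-x|\sum_{k\ge3,\ k\text{ odd}}\frac4{\sinh(k\pi^2/2\lambda)}\le m_1|y-x|\sum_{l\ge1}e^{-l\pi^2/\lambda}=\frac{m_1|y-x|}{e^{\pi^2/\lambda}-1}.\qquad\square$$
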